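\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[height=22cm,width=16cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypotheses}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\M}{\mathcal{M}_1}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Continuity of the total mass for the Smoluchowski and Flory
coagulation equations with gelling kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\small {\bf Abstract.} The total mass of every weak solution to the
Smoluchowski and Flory coagulation equations is shown to be continuous in time,
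at the gelation time as well as after it, for a class of kernels growing with a
power larger than one. This solves an open problem stated in Fournier \&
Lauren\c{c}ot (2009). For Smoluchowski's equation the class contains
$x^ay^b+x^by^a$ whenever $a+b>1$ and $|a-b|<1$, and a singularity for small
volumes is allowed. In fact, the mass is H\"older continuous for positive times,
and a moment of order larger than one appears instantaneously and stays bounded
through gelation. Power growth cannot be replaced by the mere occurrence of
gelation: for the kernel $(x+y)\log^p(e+\min\{x,y\})$ with $p>1$, and for all
initial data with finite number of particles and finite second moment, the mass
jumps at the gelation time. The proofs rest on estimates of the mass flux across
a given volume which hold for all weak solutions.}
\end{quote}

\section{Introduction}

In an aerosol, a colloidal suspension or a reacting polymer solution, particles
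meet and stick together, so that fewer and larger ones remain as time goes on.
If the system is well mixed and a particle is described by its volume alone, the
concentration $g(x,t)$ of particles of volume $x>0$ at time $t\ge0$ obeys
\begin{equation}\label{eq}
\begin{split}
\partial_t g(x,t)={}&\frac12\int_0^x\Psi(x-y,y)g(x-y,t)g(y,t)\,dy
 -g(x,t)\int_0^\infty\Psi(x,y)g(y,t)\,dy\\
&-\eps\,\ell(x)G(t)g(x,t),
\end{split}
\end{equation}
with initial condition
\begin{equation}\label{ic}
g(\cdot,0)=g^{in}\ge0 .
\end{equation}
The coagulation kernel $\Psi(x,y)$ is the rate at which volumes $x$ and $y$
merge. The total mass and the lost mass at time $t$ are
\begin{equation}\label{mass}
\M(t):=\int_0^\infty xg(x,t)\,dx,\qquad G(t):=\M(0)-\M(t).
\end{equation}
For $\eps=0$, \eqref{eq} is the Smoluchowski coagulation equation \cite{Smo}.
For $\eps=1$ it is the Flory equation, in which the lost mass goes on absorbing
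finite particles. The usual choice is then $\ell(x)=\lim_{y\to\infty}\Psi(x,y)/y$.

Each collision preserves volume. Nevertheless, if $\Psi$ grows fast enough,
matter reaches infinite volumes in finite time and forms a \emph{gel} of mass
$G(t)$. The \emph{gelation time} is $T_g:=\inf\{t\ge0: G(t)>0\}$. Since $G$ is
the order parameter of this phase transition, a basic question is whether the gel
grows continuously or whether a positive mass can turn into gel at a single
instant. The scaling theory of gelation, see \cite{HEZ} and the survey \cite{Ald},
describes a continuous transition.

Whether gelation occurs is now well understood for the usual kernels. If the
kernel grows at most linearly, all weak solutions conserve mass. This was proved
by Ball \& Carr \cite{BC} for the discrete equation, and by Barik, Giri \&
Lauren\c{c}ot \cite{BGL} for the continuous one with kernels that are singular for
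small volumes. For homogeneous kernels of degree larger than one, gelation was
established by Jeon \cite{Jeon} and by Escobedo, Mischler \& Perthame \cite{EMP}.
Recent works \cite{AIM,Fou} need a lower bound only near the diagonal, and also
cover kernels of degree one with a logarithmic factor.

Much less is known about the function $\M$ itself. For $\Psi(x,y)=xy$ it can be
computed, and it is continuous \cite{Kok,NZ}. Bilinear kernels are related to
random graphs in \cite{HP}, and special classical solutions which lose mass from
time zero are constructed in \cite{EV}. For general weak solutions, the tail and
moment estimates of \cite{EMP} are integrated in time and do not exclude a jump.
Fournier \& Lauren\c{c}ot \cite[Proposition~2.3]{FL} consider kernels comparable
to $x^\alpha y+xy^\alpha$, $\alpha\in(0,1]$, and show that $\M$ is continuous on
$(T_g,\infty)$ for the Flory equation. Their proof uses the absorption by the gel
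already present, so it applies neither at $T_g$ nor to the Smoluchowski equation.
They describe continuity at $T_g$ as ``a well-known open problem''.

The purpose of this article is to solve this problem for both equations and for
a larger class of kernels. We prove that $\M$ is continuous on $[0,\infty)$ and
locally H\"older continuous on $(0,\infty)$. We also prove that the mass carried
by volumes larger than $R$ is $O(R^{-\theta})$ for some $\theta>0$ at \emph{every}
positive time, including $T_g$. We then show that the transition is discontinuous
for a class of gelling kernels of degree one with a logarithmic factor. We know
of no earlier example of such a jump for \eqref{eq}.

Our starting point is the method of \cite{BGL}, adapted there from \cite{BC}. One
tests an arbitrary weak solution against the mass truncated at a volume $q$,
controls the singularity of $\Psi$ by a negative moment, and studies the resulting
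flux as $q\to\infty$. In \cite{BGL} the flux vanishes in the limit. Here it does
not, and we bound it from above and from below on time intervals adapted to $q$.
The lower bound is a version, localised in time, of the estimate of
\cite{EMP,Fou}.

A second idea comes from the proof by Riordan \& Warnke \cite{RW} that Achlioptas
random graph processes have continuous phase transitions: mass held by large
clusters quickly produces a giant cluster, while mass passing through a range of
sizes must leave a trace there. In \cite{RW} the trace consists of clusters which
undergo no collision at all. This is not available here, since a large particle
may be hit very many times by small ones on the relevant time scale, and we use a
moving cut-off instead. To obtain power laws, we measure time against the mass
present near or above the current volume, and iterate as in De Giorgi's decay of
oscillation.

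The hypotheses, the notion of solution and the two theorems are given in
Section~2. Continuity of the mass is proved in Section~3, and the jump is
established in Section~4.

\section{Main results}

The kernel $\Psi$ and the absorption rate $\ell$ are subject to the following
conditions.

\begin{hyp}\label{hyp}
(H1) $\Psi$ is symmetric, and $\Psi$ and $\ell$ are non-negative and measurable.

(H2) There are $k>0$, $\beta\ge0$ and $0\le\gamma<\alpha$ such that, for
$0<x\le y$,
\[
\Psi(x,y)\le
\begin{cases}
k(xy)^{-\beta} & \text{if } y<1,\\
kx^{-\beta}y^{1+\gamma} & \text{if } x<1\le y,\\
kx^{\alpha}y^{1+\gamma} & \text{if } 1\le x.
\end{cases}
\]

(H3) With $\mu:=\alpha+\gamma$, there are $\kappa>0$ and $r>1$ such that
$\Psi(x,y)\ge\kappa x^{1+\mu}$ for $1\le x\le y\le rx$.

(H4) If $\eps=1$, then $\ell(x)\le kx^{-\beta}$ for $x<1$ and
$\kappa x^\mu\le\ell(x)\le kx^\mu$ for $x\ge1$.
\end{hyp}

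Here are some examples.
\begin{itemize}
\item[(a)] Let $\eps=0$ and let $\Psi$ be homogeneous of degree $\lambda>1$.
Assume that $\inf_{[1,r]}\Psi(1,\cdot)>0$ and that $\Psi(1,y)\le Cy^\nu$ for
$y\ge1$, where $1\le\nu<(1+\lambda)/2$. One takes $\alpha=\lambda-\nu$,
$\gamma=\nu-1$ and $\beta=0$. This covers
\[
\Psi(x,y)=x^ay^b+x^by^a,\qquad a+b>1,\quad |a-b|<1,
\]
and in particular $(xy)^a$ for all $a>1/2$.
\item[(b)] The kernels of \cite{FL}, for $\eps=0$ or $\eps=1$: $\Psi$ is
comparable to $x^\alpha y+xy^\alpha$ and $\ell$ to $x^\alpha$, with
$\alpha\in(0,1]$. Here $\beta=\gamma=0$.
\item[(c)] The sum of a kernel from (a) and the Brownian kernel
$(x^{1/3}+y^{1/3})(x^{-1/3}+y^{-1/3})$, with $\beta=1/3$.
\end{itemize}

We work with measures, so that the discrete and continuous equations are treated
together. The initial condition is a non-zero, non-negative measure on
$(0,\infty)$ such that
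\[
M:=\int x\,g^{in}(dx)<\infty,\qquad N:=\int x^{-\beta}g^{in}(dx)<\infty .
\]

\begin{definition}\label{def}
A weak solution to \eqref{eq}--\eqref{ic} is a measurable family $(g_t)_{t\ge0}$
of finite non-negative measures on $(0,\infty)$ with $g_0=g^{in}$ and
$\M(t)=\int xg_t(dx)\le M$, such that
\begin{equation}\label{integ}
\int_0^t\int_{(0,q]}\Big[\eps\ell(x)+\int\Psi(x,y)g_\tau(dy)\Big]
g_\tau(dx)\,d\tau<\infty
\end{equation}
for all $t,q>0$, and
\begin{equation}\label{weak}
\int\omega\,dg_t-\int\omega\,dg_0
=\int_0^t\Big[\frac12\iint\tilde\omega\,\Psi\,dg_\tau dg_\tau
-\eps G(\tau)\int\ell\,\omega\,dg_\tau\Big]d\tau
\end{equation}
for all $t>0$ and all bounded measurable $\omega$ vanishing for large $x$. Here
$\tilde\omega(x,y):=\omega(x+y)-\omega(x)-\omega(y)$.
\end{definition}

Condition \eqref{integ} only gives a meaning to \eqref{weak}. When $\gamma=0$ it
holds as soon as $\int(x^{-\beta}+x)g_t(dx)$ is locally bounded in time. By a
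monotone class argument, it is enough to require \eqref{weak} for
$\omega\in C_c([0,\infty))$. The solutions of \cite{FL} are therefore included.
For existence results we refer to \cite{EMP,FG,FL,Jeon,Lau,Nor}. Uniqueness plays
no role in what follows.

We can now state the main result.

\begin{thm}\label{main}
Assume (H1)--(H4). There is $\theta\in(0,\mu/2]$, depending only on
$k,\kappa,r,\alpha,\gamma$, and there is $C>0$, depending only on these numbers
and on $M+N$, such that every weak solution has the following properties.
\begin{itemize}
\item[(i)] The function $\M$ is continuous on $[0,\infty)$, and
\[
0\le\M(s)-\M(t)\le C\big(1+s^{-\theta/\mu}\big)(t-s)^{\theta/\mu},
\qquad 0<s<t .
\]
In particular, $\M(T_g)=M$ if $T_g<\infty$.
\item[(ii)] For all $t>0$ and $R\ge1$,
\[
\int_{(R,\infty)}xg_t(dx)\le C\big(1+t^{-\theta/\mu}\big)R^{-\theta}.
\]
Hence every moment of order in $[1,1+\theta)$ is bounded on $[t_0,\infty)$ for
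each $t_0>0$.
\item[(iii)] Suppose that $\int_{(R,\infty)}xg^{in}(dx)\le KR^{-\vartheta}$ for
all $R\ge1$, with $K>0$ and $\vartheta\in(0,\theta]$. Then
$\sup_{t\ge0}\int_{(R,\infty)}xg_t(dx)=O(R^{-\vartheta})$, and $\M$ is H\"older
continuous with exponent $\vartheta/\mu$ on $[0,\infty)$.
\end{itemize}
\end{thm}

The exponent $\theta$ given by the proof is explicit but small, and we do not
claim that it is optimal. The second result shows what can happen when the power
$x^\alpha$ in (H2) is replaced by a power of the logarithm.

\begin{thm}\label{jump}
Let $p>1$ and $\Phi(x):=\log^p(e+x)$. Assume (H1) and that, for some
$0<\kappa\le k$ and all $x,y>0$,
\begin{equation}\label{logker}
\kappa(x+y)\Phi(\min\{x,y\})\le\Psi(x,y)\le k(x+y)\Phi(\min\{x,y\}),
\qquad \ell(x)\le k\Phi(x).
\end{equation}
Let $\eps\in\{0,1\}$ and $0<\int(1+x^2)g^{in}(dx)<\infty$. Then every weak
solution satisfies $0<T_g<\infty$ and
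\[
\M(T_g)<M=\lim_{t\uparrow T_g}\M(t).
\]
\end{thm}

\section{The total mass is continuous}

In this section $g$ is a fixed weak solution. We begin with two consequences of
Definition~\ref{def} which use only (H1). First, by \eqref{integ} and
\eqref{weak}, the restriction of $g_t$ to $(0,q]$ is continuous in time in total
variation. Second, set
\[
\LL_\tau\chi(x):=\int\Psi(x,y)[\chi(x+y)-\chi(x)]g_\tau(dy)
-\eps\ell(x)G(\tau)\chi(x).
\]
This is the generator of the mass flow process, see \cite{DFT}, with an absorption
term. Taking $\omega(x)=x\chi(x)$ in \eqref{weak} and using the symmetry of
$\Psi$, we find
\begin{equation}\label{flow}
\int x\chi(x,t)g_t(dx)-\int x\chi(x,s)g_s(dx)
=\int_s^t\int x\,(\partial_\tau\chi+\LL_\tau\chi)\,g_\tau(dx)\,d\tau
\end{equation}
when $\chi$ is bounded, independent of time, and zero for large $x$. By Fubini's
theorem, \eqref{flow} extends to bounded functions $\chi(x,\tau)$ which vanish for
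$x$ larger than a fixed number and are absolutely continuous in $\tau$, with
$|\partial_\tau\chi|$ bounded by an integrable function of $\tau$.

From now on in this section (H1)--(H4) hold. The constants $C_1,C_2,\dots$ depend
only on $k,\kappa,r,\alpha,\gamma$. For $R\ge1$ we define
\[
\psi_R(x):=\one_{[1,\infty)}(x)\min\{x/R,1\}^\alpha
\]
and the following functions of time:
\begin{align*}
B_R&:=R^{-\alpha}N+\int_{(0,R]}x\psi_R(x)g_t(dx),&
T_R&:=\int_{(R,\infty)}xg_t(dx),\\
E_R&:=B_R+T_R=R^{-\alpha}N+\int x\psi_R(x)g_t(dx),&
H_R&:=\int_{(R,\infty)}\Big(\frac xR\Big)^\gamma xg_t(dx),\\
W_R&:=E_R+G,& a_R&:=R^\mu(B_R+H_R+\eps G).
\end{align*}
Thus $E_R$ measures the mass near or above the volume $R$, and $B_R$ is the part
of it which comes from below $R$. The function $a_R$ bounds the rate at which mass
moves at that scale. Note that $\psi_R$ is non-decreasing in $x$, that $E_R$ and
$T_R$ are non-increasing in $R$, and that
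\begin{equation}\label{E0}
T_R\le H_R,\qquad 0<E_R\le\E_0:=M+N .
\end{equation}

Theorem~\ref{main} will follow by iterating the next statement.

\begin{prop}\label{decay}
There are $S\ge1$, $L>1$ and $\theta\in(0,\mu/2]$, depending only on
$k,\kappa,r,\alpha,\gamma$, with the following property. Let $R\ge1$, $t_0\ge0$
and $\E>0$ be such that $E_R\le\E$ on $[t_0,\infty)$. Then
\[
E_{LR}(t)\le L^{-\theta}\E\qquad\text{for all }\ t\ge t_0+\frac{S}{R^\mu\E}.
\]
If in addition $T_R(t_0)<\E/2$, this bound holds for all $t\ge t_0$.
\end{prop}

Its proof requires five lemmas.

\subsection{Flux estimates}

Small volumes are handled as in \cite{BGL}. Let $\rho(x):=x^{-\beta}$ for $x<1$
and $\rho(x):=x^\alpha$ for $x\ge1$. By (H2),
\begin{equation}\label{rho}
\Psi(x,y)\le k\rho(x)y^{1+\gamma}\qquad\text{if } y\ge\max\{x,1\}.
\end{equation}

\begin{lem}\label{small}
For $t\ge0$ and $R\ge1$,
\[
\int x^{-\beta}g_t(dx)\le N,\qquad
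\int_{(0,R]}x\rho(x)g_t(dx)\le R^\alpha B_R(t).
\]
\end{lem}

\begin{proof}
For $\delta,q>0$, the function $\omega(x)=(x+\delta)^{-\beta}\one_{(0,q]}(x)$ is
non-negative and non-increasing, so $\tilde\omega\le0$. Since $G\ge0$,
\eqref{weak} gives $\int\omega\,dg_t\le N$. Letting $\delta\to0$ and $q\to\infty$
proves the first bound. The second follows because $x\rho(x)\le x^{-\beta}$ on
$(0,1)$.
\end{proof}

The next lemma says that mass cannot stay long above the volume $R$ without being
lost.

\begin{lem}\label{lower}
The function $G$ is non-decreasing and right-continuous. There is $C_1>0$ such
that, for $R\ge1$ and $0\le s\le t$,
\begin{equation}\label{diss}
R^\mu\int_s^t\big(H_R^2+\eps GT_R\big)\,d\tau
\le C_1\big[T_R(t)+G(t)-G(s)\big].
\end{equation}
\end{lem}

\begin{proof}
Let $n>q>0$ and $\omega(x)=\min\{x,q\}\one_{(0,n]}(x)$. Then $\tilde\omega\le0$
everywhere and $\tilde\omega\le-q$ on $(q,n]^2$. We insert $\omega$ in
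\eqref{weak} and let $n\to\infty$ to get
\begin{equation}\label{trunc}
\begin{split}
\frac q2\int_s^t\iint_{(q,\infty)^2}\Psi\,dg_\tau dg_\tau\,d\tau
&+\eps\int_s^tG\int\ell(x)\min\{x,q\}g_\tau(dx)\,d\tau\\
&\le\int\min\{x,q\}(g_s-g_t)(dx).
\end{split}
\end{equation}
Dropping the first term and letting $q\to\infty$ yields
\[
0\le\eps\int_s^tG\int x\ell(x)g_\tau(dx)\,d\tau\le G(t)-G(s).
\]
Hence $G$ is non-decreasing and, by (H4), the second term in \eqref{diss} obeys
the stated bound. Being the supremum over $q$ of the continuous functions
$\int_{(0,q]}xg_t(dx)$, the non-increasing function $\M$ is lower semicontinuous,
and thus right-continuous.

Let $D:=T_R(t)+G(t)-G(s)$. For $q\ge R$, the right-hand side of \eqref{trunc} is
at most $\M(s)-[\M(t)-T_R(t)]=D$. Set $q_j:=r^jR$ and
$m_j(\tau):=\int_{(q_j,q_{j+1}]}xg_\tau(dx)$ for $j\ge0$. On $(q_j,q_{j+1}]^2$ we
have $\Psi\ge\kappa q_j^{1+\mu}$ by (H3), and
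$g_\tau((q_j,q_{j+1}])\ge m_j(\tau)/(rq_j)$. Therefore \eqref{trunc} with $q=q_j$
gives
\[
\int_s^tm_j^2\,d\tau\le\frac{2r^2}{\kappa}\,q_j^{-\mu}D .
\]
Since $H_R\le\sum_jr^{(j+1)\gamma}m_j$, Minkowski's inequality implies that
\[
\|H_R\|_{L^2(s,t)}\le r^{1+\gamma}\Big(\frac{2D}{\kappa R^\mu}\Big)^{1/2}
\sum_{j\ge0}r^{j(\gamma-\alpha)/2}.
\]
The series converges because $\gamma<\alpha$, and \eqref{diss} follows.
\end{proof}

In particular, $a_R$ is locally integrable in time. We turn to the upper bound on
the flux. Its important feature is the factor $B_R$.

\begin{lem}\label{upper}
For $R\ge1$, the function $W_R$ is locally absolutely continuous and
\[
0\le W_R'\le C_2\,a_RB_R\quad\text{a.e.},\qquad C_2:=2^{\alpha+1}k .
\]
\end{lem}

\begin{proof}
We have $W_R(t)=M+R^{-\alpha}N-\int x(1-\psi_R)g_t(dx)$, and $1-\psi_R$ vanishes
for $x\ge R$. By \eqref{flow}, $W_R$ is locally absolutely continuous and
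\begin{equation}\label{Wp}
W_R'=\int_{(0,R]}x\big[J(x)+\eps G\,\ell(x)(1-\psi_R(x))\big]g_t(dx),
\end{equation}
where
\[
J(x):=\int\Psi(x,y)[\psi_R(x+y)-\psi_R(x)]g_t(dy)\ge0 .
\]
Fix $x\le R$. We split $J(x)$ according to the value of $y$, and use (H2),
\eqref{rho} and Lemma~\ref{small}.

If $x<1$ and $y<1$, the increment of $\psi_R$ is at most $2^\alpha R^{-\alpha}$
and $\Psi(x,y)\le k\rho(x)y^{-\beta}$. The contribution to $J(x)$ is at most
$2^\alpha k\rho(x)R^{-\alpha}N\le2^\alpha k\rho(x)B_R$.

If $x\ge1$ and $y<x$, the increment is at most
$R^{-\alpha}[(x+y)^\alpha-x^\alpha]\le2^\alpha R^{-\alpha}x^{\alpha-1}y$, and
$\Psi(x,y)\le k\rho(y)x^{1+\gamma}$. The contribution is at most
$2^\alpha kx^{\alpha+\gamma}B_R\le2^\alpha k\rho(x)R^\gamma B_R$.

If $y\ge\max\{x,1\}$, the increment is at most
$\psi_R(2y)\le2^\alpha\psi_R(y)$. The contribution is at most
\[
2^\alpha k\rho(x)\int y^{1+\gamma}\psi_R(y)g_t(dy)
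\le2^\alpha k\rho(x)R^\gamma(B_R+H_R).
\]

For a given $x$ only one of the first two cases occurs, so
$J(x)\le C_2\rho(x)R^\gamma(B_R+H_R)$. Moreover,
$\eps\ell(x)\le\eps k\rho(x)R^\gamma$ on $(0,R]$ by (H4). Inserting these bounds
in \eqref{Wp} and using Lemma~\ref{small} once more completes the proof.
\end{proof}

The two flux estimates together control what happens on a short time interval.

\begin{lem}\label{short}
There is $C_3>0$ with the following property. Let $R\ge1$, $\E>0$, $S\ge1$ and
$0\le s\le t$ satisfy
\[
E_R\le\E\ \text{ on }[s,t],\qquad R^\mu\int_s^t(\E+\eps G)\,d\tau\le S .
\]
Then
\[
\int_s^ta_R\,d\tau\le C_3S,\qquad G(t)-G(s)\le(1+C_2C_3S)\E .
\]
\end{lem}

\begin{proof}
Let $X:=\int_s^ta_R\,d\tau$, which is finite. By Lemma~\ref{upper},
\begin{equation}\label{Dbound}
T_R(t)+G(t)-G(s)\le W_R(t)-G(s)=E_R(s)+W_R(t)-W_R(s)\le(1+C_2X)\E .
\end{equation}
Since $R^\mu(t-s)\le S/\E$, the Cauchy--Schwarz inequality, \eqref{diss} and
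Young's inequality give
\[
X\le S+R^\mu\int_s^tH_R\,d\tau\le S+\big(C_1S(1+C_2X)\big)^{1/2}
\le S+\frac{1+C_2X}{2C_2}+\frac{C_1C_2S}2 .
\]
Thus $X\le C_3S$ with $C_3:=2+C_2^{-1}+C_1C_2$. The second assertion follows from
\eqref{Dbound}.
\end{proof}

\subsection{Persistence of intermediate volumes}

We now show that mass lying below a volume $P$ at time $s$ leaves a trace below
$3P$ at a later time $t$. Collisions with particles smaller than an auxiliary
volume $R$ are treated as a drift, and all other collisions as a loss. Set
\[
k_0:=3^{1+\mu}k,\qquad c:=1-(3/4)^\alpha .
\]

\begin{lem}\label{persist}
Let $1\le R\le P$ and $0\le s\le t$ satisfy
\begin{equation}\label{drift}
k_0P^\gamma R^\alpha\int_s^tB_R\,d\tau\le1 .
\end{equation}
Then, with $b:=k_0P^\mu\big[(P/R)T_R+H_P+\eps G\big]$,
\[
B_P(s)\le\frac3c\,\exp\Big(\int_s^tb\,d\tau\Big)\big[E_P(t)-E_{4P}(t)\big].
\]
\end{lem}

\begin{proof}
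For $\tau\in[s,t]$ define
\[
\xi(\tau):=2P+k_0P^{1+\gamma}R^\alpha\int_s^\tau B_R,\qquad
\chi(x,\tau):=\psi_P(x)\,(\xi(\tau)-x)_+\exp\Big(\int_s^\tau b\Big).
\]
By \eqref{drift}, $2P\le\xi\le3P$. As $b$ is integrable, $\chi$ is admissible in
\eqref{flow}. We claim that
\begin{equation}\label{subsol}
\partial_\tau\chi+\LL_\tau\chi\ge0 .
\end{equation}
If $x<1$ or $x\ge\xi(\tau)$, then $\chi(x,\tau)=0$ and both terms are
non-negative. Let $1\le x<\xi(\tau)$. Since $\psi_P$ is non-decreasing,
\[
\psi_P(x+y)(\xi-x-y)_+-\psi_P(x)(\xi-x)\ge-\psi_P(x)\min\{y,\xi-x\}.
\]
It is therefore enough to check that
\begin{equation}\label{two}
\int_{(0,R]}y\Psi(x,y)g_\tau(dy)\le\xi',\qquad
\int_{(R,\infty)}\Psi(x,y)g_\tau(dy)+\eps\ell(x)G\le b .
\end{equation}
For $y\le R$ we have $\Psi(x,y)\le k\rho(y)(3P)^{1+\gamma}$ by \eqref{rho},
whether $y\le x$ or $x<y$. Lemma~\ref{small} then gives the first inequality. For
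$y>R$, (H2) yields $\Psi(x,y)\le k_0P^\alpha\max\{P,y\}^{1+\gamma}$. This is at
most $k_0P^\mu(P/R)y$ if $y\le P$, and equals $k_0P^\mu(y/P)^\gamma y$ if $y>P$.
Also $\eps\ell(x)\le\eps k_0P^\mu$ by (H4). This proves the second inequality in
\eqref{two}, and hence \eqref{subsol}.

By \eqref{flow} and \eqref{subsol},
\[
P\int_{(0,P]}x\psi_P\,g_s(dx)
\le3P\exp\Big(\int_s^tb\Big)\int_{(0,3P]}x\psi_P\,g_t(dx),
\]
and consequently
\[
B_P(s)\le3\exp\Big(\int_s^tb\Big)
\Big[P^{-\alpha}N+\int_{(0,3P]}x\psi_P\,g_t(dx)\Big].
\]
Finally, $\psi_P-\psi_{4P}$ is non-negative everywhere and at least $c\psi_P$ on
$(0,3P]$, while $1-4^{-\alpha}\ge c$. The last bracket is thus at most
$[E_P(t)-E_{4P}(t)]/c$.
\end{proof}

\subsection{Decay across scales}

Suppose that $E$ hardly decreases from one scale to the next at some time. By
Lemma~\ref{persist}, that scale was almost empty during a preceding time interval.
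By Lemma~\ref{upper}, almost no mass crossed it. The mass found above it was
therefore there during the whole interval, which Lemma~\ref{lower} forbids if the
interval is long. Here are the details.

\begin{proof}[Proof of Proposition~\ref{decay}]
We choose, in this order,
\[
S:=1+6C_1,\quad A:=\max\{1,(k_0S)^{1/\alpha}\},\quad L:=4A,\quad
C_4:=\frac3c\,e^{k_0(A+C_3)S},
\]
and then $\theta\in(0,\mu/2]$ so small that $\delta:=1-L^{-\theta}$ satisfies
\begin{equation}\label{delta}
(1+C_4+C_2C_3C_4S)\,\delta\le\frac12 .
\end{equation}
Set $P:=AR$, so that $LR=4P$ and $E_P\le E_R\le\E$ on $[t_0,\infty)$. Assume that
\begin{equation}\label{contra}
E_{4P}(t)>(1-\delta)\E
\end{equation}
for some $t\ge t_0$. Both assertions of the proposition follow once we show that
\begin{equation}\label{goal}
t-t_0<\frac S{R^\mu\E}\qquad\text{and}\qquad T_R(t_0)\ge\frac\E2 .
\end{equation}
Let $s$ be the smallest number in $[t_0,t]$ such that
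\[
I(s):=P^\mu\int_s^t(\E+\eps G)\,d\tau\le S .
\]

\emph{Step 1: $B_P$ is small on $[s,t]$.} We have $P^\mu\E(t-s)\le S$, and
Lemma~\ref{short} at the scale $P$ gives $\int_s^ta_P\le C_3S$. Since
$B_R\le\E$ and $T_R\le\E$,
\[
k_0P^\gamma R^\alpha\int_s^tB_R\le k_0A^{-\alpha}S\le1,\qquad
\int_s^tb\le k_0(A+C_3)S .
\]
Lemma~\ref{persist} thus applies on $[\tau,t]$ for every $\tau\in[s,t]$. By
\eqref{contra}, $E_P(t)-E_{4P}(t)\le\delta\E$, so that
\begin{equation}\label{Bsmall}
B_P(\tau)\le C_4\delta\E,\qquad\tau\in[s,t].
\end{equation}

\emph{Step 2: $T_P$ is large on $[s,t]$.} By Lemma~\ref{upper} and
\eqref{Bsmall},
\begin{equation}\label{Wsmall}
0\le W_P(t)-W_P(\tau)\le C_2C_3C_4S\,\delta\E,\qquad\tau\in[s,t].
\end{equation}
Recall that $G$ is non-decreasing and that $E_P(t)\ge E_{4P}(t)$. From
\eqref{delta}, \eqref{contra}, \eqref{Bsmall} and \eqref{Wsmall} we obtain
\begin{equation}\label{Tlarge}
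T_P(\tau)=E_P(t)+[G(t)-G(\tau)]-[W_P(t)-W_P(\tau)]-B_P(\tau)\ge\frac\E2,
\qquad\tau\in[s,t].
\end{equation}

\emph{Step 3: conclusion.} By \eqref{Wsmall} and \eqref{delta},
\[
T_P(t)+G(t)-G(s)\le E_P(s)+W_P(t)-W_P(s)\le\frac32\E .
\]
On the other hand, \eqref{Tlarge} and $H_P\ge T_P$ imply that
$H_P^2+\eps GT_P\ge\E(\E+\eps G)/4$ on $[s,t]$. Lemma~\ref{lower} at the scale $P$
now gives $I(s)\le6C_1<S$. Since $I$ is continuous and $s$ is minimal, this forces
$s=t_0$. Then $P^\mu\E(t-t_0)<S$, and $T_R(t_0)\ge T_P(t_0)\ge\E/2$ by
\eqref{Tlarge}. This is \eqref{goal}.
\end{proof}

\subsection{Time continuity}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $S$, $L$ and $\theta$ be given by Proposition~\ref{decay}, and set
$C_5:=S/(1-L^{-\mu/2})$. Fix $t>0$ and define
\[
R_0:=\max\Big\{1,\Big(\frac{C_5}{\E_0t}\Big)^{1/\mu}\Big\},\qquad
t_0:=0,\qquad t_{n+1}:=t_n+\frac{S}{(L^nR_0)^\mu L^{-n\theta}\E_0}.
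\]
Starting from \eqref{E0}, Proposition~\ref{decay} shows by induction that
$E_{L^nR_0}\le L^{-n\theta}\E_0$ on $[t_n,\infty)$. Since $\theta\le\mu/2$, we
have $t_n\le C_5/(R_0^\mu\E_0)\le t$ for all $n$. Using the monotonicity of $E_R$
in $R$, and \eqref{E0} for $R<R_0$, we conclude that
\begin{equation}\label{Edecay}
E_R(t)\le L^\theta\E_0\Big(\frac{R_0}R\Big)^\theta
\le C\big(1+t^{-\theta/\mu}\big)R^{-\theta},\qquad R\ge1,\ t>0 .
\end{equation}
This proves the tail bound in (ii). The moment bounds follow from the formula
$\int x^{1+h}g_t(dx)=h\int_0^\infty R^{h-1}\int_{(R,\infty)}xg_t(dx)\,dR$ with
$0<h<\theta$.

Next, let $0\le s<t\le s+1$ and $R:=(t-s)^{-1/\mu}\ge1$. Set
$\E:=\sup_{[s,t]}E_R\le\E_0$. Then $R^\mu\int_s^t(\E+\eps G)\le2\E_0$, and
Lemma~\ref{short}, with $1+2\E_0$ in place of $S$, gives
\begin{equation}\label{modulus}
0\le\M(s)-\M(t)\le\big[1+C_2C_3(1+2\E_0)\big]\sup_{[s,t]}E_R .
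\end{equation}
Together with \eqref{Edecay}, this is the inequality in (i) for $t-s\le1$. For
$t-s>1$ it holds with any $C\ge M$. Hence $\M$ is continuous on $(0,\infty)$, and
it is continuous at $0$ by Lemma~\ref{lower}. This proves (i).

For (iii), let $\E_*:=\E_0+3K$. Then $T_{L^n}(0)<L^{-n\vartheta}\E_*/2$ for all
$n\ge0$. The second part of Proposition~\ref{decay}, with $t_0=0$, shows by
induction that $E_{L^n}\le L^{-n\vartheta}\E_*$ on $[0,\infty)$. Thus
$E_R(t)\le L^\vartheta\E_*R^{-\vartheta}$ for all $R\ge1$ and $t\ge0$, and the
H\"older bound follows from \eqref{modulus}.
\end{proof}

\begin{rem}
Theorem~\ref{main} also describes the birth of the giant particle in the
Marcus--Lushnikov process. Let the kernel and the initial data satisfy Assumptions
$(A_\alpha)$ and $(I)$ of \cite{FL}, and let $Z_n(t)$ be the fraction of the mass
held by the largest particle. Consider a convergent subsequence of the processes,
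realised on one probability space. By \cite[Theorem~2.5]{FL}, the limit almost
surely solves the Flory equation, and
$\mathbb E\sup_{t\ge T_g+h}|Z_n(t)-G(t)|\to0$ for every $h>0$. Since $Z_n$ and $G$
are non-negative and non-decreasing,
\[
\sup_{t\ge0}|Z_n(t)-G(t)|\le G(T_g+h)+\sup_{t\ge T_g+h}|Z_n(t)-G(t)| .
\]
By Theorem~\ref{main} and dominated convergence, $\mathbb E\,G(T_g+h)\to0$ as
$h\to0$. Hence $\mathbb E\sup_{t\ge0}|Z_n(t)-G(t)|\to0$, and no neighbourhood of
the gelation time has to be excluded.
\end{rem}

\section{The total mass may jump}

In this section the assumptions of Theorem~\ref{jump} are in force and $g$ is a
weak solution. We show that a fixed amount of mass stays above a volume which
tends to infinity in finite time, while no mass is lost before that time.

The function $\Phi$ is increasing and satisfies
\begin{equation}\label{Phi}
1\le\Phi(x)\le c_p(1+x)^{1/2},\qquad\Phi(x^2)\le2^p\Phi(x),
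\end{equation}
for some $c_p>0$. We use the notation
\[
\Lambda(t):=\int x\Phi(x)g_t(dx),\qquad u(t):=\int_0^t\Lambda\,d\tau,\qquad
Y_0:=\int x^2g^{in}(dx).
\]

\subsection{Moment estimates}

\begin{lem}\label{second}
There is $t_*\in(0,\infty]$ such that, for $t\in[0,t_*)$, one has $u(t)<\infty$,
$G(t)=0$ and
\begin{equation}\label{M2}
\int x^2g_t(dx)\le Y_0e^{4ku(t)} .
\end{equation}
Moreover, $\Lambda$ is locally bounded on $[0,t_*)$, and $u(t)\to\infty$ as
$t\uparrow t_*$.
\end{lem}

\begin{proof}
For $q>0$ let $\Lambda_q(t):=\int_{(0,q]}x\Phi(x)g_t(dx)$ and
\[
V_q(t):=\int x\min\{x,q\}g_t(dx)+qG(t)=qM-\int x(q-x)_+g_t(dx).
\]
By \eqref{flow},
\[
V_q'=\iint x\Psi(x,y)\big[\min\{x+y,q\}-\min\{x,q\}\big]g_t(dy)g_t(dx)
+\eps G\int x\ell(x)(q-x)_+g_t(dx)\ge0 .
\]
The bracket vanishes for $x\ge q$ and is at most $\min\{y,q\}$. For $x<q$, the
first integrand is therefore at most $2kx^2y\Phi(y)$ if $y\le x$, and at most
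$2kx\Phi(x)\,y\min\{y,q\}$ if $y>x$. The last term is at most $k\Lambda_qqG$.
Together with \eqref{Phi}, this gives
\begin{equation}\label{Vq}
V_q'\le4k\Lambda_qV_q,\qquad\Lambda_q\le\min\{\Lambda,c_p(M+V_q)\}.
\end{equation}

Let $V:=\sup_qV_q$. This function is non-decreasing. It equals
$\int x^2g_t(dx)$ if $G(t)=0$ and is infinite otherwise. By \eqref{Vq},
$V_q'\le4kc_p(M+V_q)V_q$ for every $q$. Hence, if $V$ is finite at some time, it
remains finite for a short while. It follows that
$t_*:=\sup\{t:V(t)<\infty\}$ is positive, and that $V(t_*)=\infty$ if
$t_*<\infty$. On $[0,t_*)$ we have $G=0$, and $\Lambda\le c_p(M+V)$ is locally
bounded.

By \eqref{Vq} and Gronwall's lemma, $V(t)\le Y_0e^{4ku(t)}$ for all $t\ge0$, which
proves \eqref{M2}. If $t_*<\infty$, it also shows that $u(t_*)=\infty$, and
$u(t)\to\infty$ as $t\uparrow t_*$ by monotone convergence. If $t_*=\infty$, the
same conclusion holds because $\Lambda\ge M$.
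\end{proof}

\begin{lem}\label{support}
For $t\in(0,t_*)$, the support of $g_t$ is unbounded.
\end{lem}

\begin{proof}
Otherwise let $z\in(0,\infty)$ be the largest point of the support. Then
$\int_{(0,z]}xg_t(dx)=M$, and \eqref{flow} with $\chi=\one_{(0,z]}$ gives
\[
\int_0^t\iint_{\{x\le z<x+y\}}x\Psi(x,y)g_\tau(dy)g_\tau(dx)\,d\tau\le0 .
\]
Since $\Psi>0$, we get $g_\tau((z/2,z])=0$ for almost all $\tau<t$, and then for
$\tau=t$ by continuity. This contradicts the choice of $z$.
\end{proof}

\subsection{A moving barrier}

Set
\[
\Gamma:=8k+2,\qquad v:=\min\{1,2^{-p-1}\kappa\},\qquad
\sigma:=\frac12\Big(\frac v{2\Gamma}\Big)^p\in(0,1),\qquad
\xi(t):=e^{vu(t)} .
\]
By Lemma~\ref{second} we may fix $t_1\in(0,t_*)$ such that, on $[t_1,t_*)$,
\begin{equation}\label{late}
u\ge1,\qquad\xi^\sigma\ge2,\qquad2c_pY_0e^{-u}\le M/2 .
\end{equation}

\begin{lem}\label{speed}
For $t\in[t_1,t_*)$ and $x>\xi(t)$,
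\[
\int\Psi(x,y)\Big[1-\Big(\frac x{x+y}\Big)^\sigma\Big]g_t(dy)
\ge\sigma v\Lambda(t).
\]
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{pointwise}
\Psi(x,y)\Big[1-\Big(\frac x{x+y}\Big)^\sigma\Big]
\ge2^{-p}\kappa\sigma\,y\Phi(y),\qquad0<y\le e^{\Gamma u}.
\end{equation}
If $y\le x^2$, then $\Phi(\min\{x,y\})\ge2^{-p}\Phi(y)$ by \eqref{Phi}. The bracket
is at least $\sigma y/(x+y)$ by concavity, so \eqref{pointwise} follows from
\eqref{logker}. If $x^2<y\le e^{\Gamma u}$, the bracket is at least
$1-\xi^{-\sigma}\ge1/2$. Moreover $\Phi(x)\ge(vu)^p$ and
$\Phi(y)\le(2\Gamma u)^p$. The left-hand side of \eqref{pointwise} is then at
least $\kappa\sigma y\Phi(y)$.

Next, by \eqref{Phi}, \eqref{M2} and \eqref{late},
\[
\int_{(e^{\Gamma u},\infty)}y\Phi(y)g_t(dy)
\le2c_pe^{-\Gamma u/2}Y_0e^{4ku}=2c_pY_0e^{-u}\le\frac M2\le\frac\Lambda2 .
\]
Integrating \eqref{pointwise} thus gives the lower bound
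$2^{-p-1}\kappa\sigma\Lambda\ge\sigma v\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{jump}]
For $t\in[t_1,t_*)$ let $w(x,t):=\min\{1,(\xi(t)/x)^\sigma\}$, which is
non-increasing in $x$. For $x<\xi(t)$ we have $\partial_tw=0$ and $\LL_tw\le0$. For
$x>\xi(t)$ we have $\partial_tw=\sigma v\Lambda w$, while
$\LL_tw\le-\sigma v\Lambda w$ by Lemma~\ref{speed}. As $\xi$ is strictly
increasing, each $x$ equals $\xi(t)$ for at most one $t$. Hence
$\partial_tw+\LL_tw\le0$.

The same inequality holds for $w\one_{(0,q]}$, since the cut-off can only decrease
$w(x+y,t)$ when $x\le q$. We apply \eqref{flow} to this function and let
$q\to\infty$ to obtain
\[
\int_{(0,\xi(t)]}xg_t(dx)\le\int xw(x,t)g_t(dx)
\le\int xw(x,t_1)g_{t_1}(dx)=:M-m,\qquad t\in[t_1,t_*).
\]
Here $m>0$, because $g_{t_1}$ charges $(\xi(t_1),\infty)$ by Lemma~\ref{support}.

Since $\M=M$ on $[0,t_*)$, a mass at least $m$ lies above $\xi(t)$. Therefore
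$u'=\Lambda\ge m(vu)^p$ almost everywhere on $[t_1,t_*)$. As $p>1$ and $u$ is
finite on $[0,t_*)$, we conclude that $t_*<\infty$.

Finally, fix $q>0$. For $t$ close to $t_*$ we have $\xi(t)>q$, so that
$\int_{(0,q]}xg_t(dx)\le M-m$. By continuity this also holds at $t=t_*$, and
letting $q\to\infty$ gives $\M(t_*)\le M-m$. Thus $T_g=t_*$, and the mass drops by
at least $m$ at that time.
\end{proof}

\begin{rem}
Theorem~\ref{jump} is not vacuous. For $\Psi(x,y)=(x+y)\Phi(\min\{x,y\})$ and
$\ell=\Phi$, global solutions to the Flory equation are provided by \cite{FG}.

For $\eps=0$, let $g^{in}$ be carried by the positive integers, and let $g^n$ solve
the equation with kernel $\Psi\one_{(0,n]^2}$, which reduces to a finite system of
differential equations. Inequality \eqref{trunc} uses only (H1), so it holds for
$g^n$, and its right-hand side is at most $M$. We integrate it against
$dq/(q\Phi(q))$ over $(R,\infty)$ and use $\int_R^zdq/\Phi(q)\ge z/(2\Phi(z))$ for
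$z\ge2R$. This gives
\[
\frac\kappa4\int_0^\infty\Big(\int_{(2R,n]}y\,g^n_t(dy)\Big)^2dt
\le M\int_R^\infty\frac{dq}{q\Phi(q)},
\]
and the right-hand side tends to zero as $R\to\infty$. For each $i$, the functions
$t\mapsto g^n_t(\{i\})$ are bounded and Lipschitz continuous uniformly in $n$.
Along a subsequence they converge locally uniformly for all $i$. The last estimate
allows us to pass to the limit in the loss term, so the limit is a global weak
solution.
\end{rem}

\end{document}
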